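\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\def\E{\mathop{\mathbb{E}}}
\def\F{\mathbb{F}}
\def\eps{\epsilon}
\def\del{\delta}
\def\one{\mathbf{1}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem*{hypA}{Hypothesis A}
\newtheorem*{hypB}{Hypothesis B}
\newtheorem*{hypC}{Hypothesis C}

\begin{document}

\title{Nested Planting: Hidden Dense Subhypergraphs and\\ Public-Key Encryption from Planted CSP's}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A planted constraint satisfaction problem of distribution complexity $r$ can be solved efficiently from $\tilde O(n^{r/2})$ clauses. Feldman, Perkins, and Vempala conjectured that this is optimal once a constant fraction of the clauses is random. We show that a weak form of their conjecture, with $n^{\Omega(r)}$ in place of $n^{r/2}$, is enough to hide a trapdoor. For every $\gamma>0$ we sample hypergraphs of constant arity on $N$ vertices that polynomial-size circuits cannot tell from random ones, although some set of $N^{\gamma}$ vertices contains at least $N$ edges.

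Since the work of Applebaum, Barak, and Wigderson, the possibility of hiding such a set has been a separate assumption in cryptography. Our theorem replaces it. We obtain public-key encryption from the planted CSP conjecture and the hardness of noisy $k$-XOR with $n^{ck}$ equations and noise rate $n^{-\nu}$, for arbitrarily small constants $c,\nu>0$. Both are search problems on random instances with a uniformly random Boolean secret. A variant of the scheme uses constant noise throughout.

The construction plants a logarithmic number of assignments, each on the true literals of the one before. At a fixed distribution complexity this process stops at sets of size $\sqrt N$. Lowering the complexity from round to round takes it down to $N^{\gamma}$.
\end{abstract}

\section{Introduction}

Planted constraint satisfaction problems are among the simplest problems that appear to be hard on average. One fixes a distribution $Q$ on $\{\pm1\}^k$, hides an assignment $\sigma$ to $n$ Boolean variables, and publishes random $k$-tuples of literals whose values under $\sigma$ are distributed according to $Q$. If $Q$ is $(r-1)$-wise but not $r$-wise uniform, the subsampled power iteration of Feldman, Perkins, and Vempala \cite{FPV15} recovers $\sigma$ from $O(n^{r/2}\log n)$ clauses. The same authors proved a nearly matching lower bound for statistical algorithms. They conjectured that it holds for all efficient algorithms when $Q$ is mixed with a constant amount of uniform noise \cite{FPV18}.

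The conjecture is a natural basis for private-key cryptography. Public-key cryptography needs more, namely a hard instance together with a trapdoor. Applebaum, Barak, and Wigderson \cite{ABW10} proposed the following one. Publish a hypergraph that looks random but has a small set $S$ of vertices containing many edges. A sender encrypts by writing noisy linear equations on the edges. An eavesdropper faces a system in all the variables, while the receiver, who knows $S$, faces a system in only $|S|$ of them.

To prove this scheme secure one needs to know that $S$ stays hidden. In \cite{ABW10} and its successors \cite{BKR23,HS26}, the secrecy of the planted subhypergraph is an additional conjecture. It looks quite different from the planted CSP conjecture. An assignment splits the literals into two equal halves, and it changes the probability of any clause by a constant factor. The trapdoor is a polynomially small set, and it raises the probability of the edges inside it by a polynomial factor. In this paper we build the second kind of structure from the first.

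\subsection{Our results and techniques}

We assume that there is a constant $c>0$ such that noisy planted CSP's of distribution complexity $r$ cannot be solved from $n^{cr}$ clauses. We use this only when $Q$ is a noisy version of the uniform distribution on a binary linear code.

\begin{itemize}
\item \textbf{Small dense sets can be hidden} (Theorem \ref{thm:hide}). For every $\gamma>0$ and all large constants $k$, one can sample a pseudorandom $k$-uniform hypergraph on $N$ vertices in which a set of at most $N^\gamma$ vertices contains $N^{\Omega(k)}$ edges.
\item \textbf{Public-key encryption} (Theorem \ref{thm:pke}). Suppose also that noisy $k$-XOR is hard with $n^{\Omega(k)}$ equations at \emph{some} inverse polynomial noise rate. Then semantically secure public-key encryption exists. For example, hardness with $n^{k/1000}$ equations at noise rate $n^{-1/1000}$ is enough. This second assumption can be replaced by a vector-valued one in which $99\%$ of the equations are corrupted.
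\item \textbf{Expansion cannot be certified} (Corollary \ref{cor:cert}). There are random hypergraphs in which every set of up to $N^{1-\gamma}$ edges expands, but for which no efficient algorithm can even rule out $N$ edges on $N^{\gamma}$ vertices.
\end{itemize}

The sampler works in rounds. We regard the vertices as literals and plant an assignment, using a distribution $Q$ that gives the all-true pattern as much weight as its complexity allows. The true literals form half of the vertices, and they contain far more than their share of the edges. We then regard the true literals as the literals of a new, smaller CSP, and repeat. Each round is invisible by the hypothesis, so a hybrid argument shows that the result is pseudorandom.

The difficulty is to keep any edges. A round of complexity $r$ retains at most a $2^{-(r-1)}$ fraction of them, and the first round can start with only about $N^{r/2}$. For fixed $r$ the planted set therefore ceases to be dense at size $\sqrt N$. However, a later round acts on fewer clauses, so a smaller complexity suffices to hide it, and a smaller complexity loses fewer edges. We keep the arity $k$ fixed and let $r$ follow the number of surviving edges. The logarithm of that number then decays multiplicatively, and it remains of order $k\log N$ all the way down to sets of size $N^\gamma$.

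Section \ref{sec:model} states the hypotheses and theorems. Section \ref{sec:sampler} describes the sampler, and Section \ref{sec:pke} turns it into an encryption scheme. Section \ref{sec:fixed} explains the square-root barrier. Section \ref{sec:analysis} contains the analysis of the sampler.

\subsection{Related work}

\subsubsection*{Hardness of planted CSP's}

The evidence for the conjecture of \cite{FPV18} includes the statistical query bounds of that paper and the sum-of-squares bounds of Kothari, Mori, O'Donnell, and Witmer \cite{KMOW17}. Related hypotheses are due to Feige \cite{Fei02}, Alekhnovich \cite{Ale03}, and Barak, Kindler, and Steurer \cite{BKS13}. The noise in the conjecture is there to exclude algebraic attacks such as those of Applebaum and Lovett \cite{AL18}. Search-to-decision reductions for problems of this type were given by Applebaum \cite{App13} and by Bogdanov, Sabin, and Vasudevan \cite{BSV19}. Lemma \ref{lem:s2d} is a simple reduction of the same kind, included so that our hypotheses can be stated for search.

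\subsubsection*{Dense subgraphs}

That the true literals of a satisfiable formula form an unusually dense set was observed by Feige \cite{Fei02}, and one round of our sampler is this observation. Alon, Arora, Manokaran, Moshkovitz, and Weinstein \cite{AAMMW11} developed it for densest subgraph. Applebaum \cite{App13} derived a polynomial inapproximability gap for densest subhypergraph from local pseudorandom generators. Codes of small dimension and large dual distance were used as predicates in the integrality gaps of Tulsiani \cite{Tul09} and Bhaskara et al.\ \cite{BCGVZ12}. Planted dense sets smaller than $\sqrt N$ are the subject of the log-density conjecture \cite{BCCFV10}, for which there are low-degree lower bounds \cite{DMW23}. We know of no earlier reduction that hides such a set using CSP's with a fixed planting distribution.

\subsubsection*{Comparison with previous work}

Alekhnovich \cite{Ale03} built public-key encryption from noisy linear equations at noise rate about $n^{-1/2}$. Yu and Zhang \cite{YZ16} handled dense equations with constant noise, under a subexponential assumption and with quasi-polynomial security.

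The first scheme of \cite{ABW10} uses noisy 3-XOR alone, with $n^{1.4}$ equations and noise rate $n^{-0.2}$. Its trapdoor is a linear dependency that occurs naturally in the random system and is short enough to escape the noise. That approach needs hardness in a regime where the equations can be distinguished from random given advice about the matrix. Our XOR hypothesis can be placed far from that regime: the shortest dependency may have size $n^{0.99}$ while the noise rate is $n^{-0.01}$.

The closest work is the second scheme of \cite{ABW10}, which combines noisy XOR with their decisional unbalanced expansion assumption. We follow its design and replace that assumption by Theorem \ref{thm:hide}. Bogdanov, Kothari, and Rosen \cite{BKR23} use Goldreich's generator and a planted structure of logarithmic size. Ghosal, Hair, Jain, and Sahai \cite{GHJS25} combine planted clique with the hardness of noisy equations on arbitrary expanders. Assumptions about arbitrary expanders have since met with counterexamples \cite{BLRS26,HS26,Ref26}; ours concern only random instances. Hair and Sahai \cite{HS26} obtain encryption from scalar $k$-XOR with constant noise, which is a weaker XOR assumption than ours, together with a new conjecture that a fixed expander can be hidden in a random hypergraph.

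Three limitations should be noted. We do not obtain encryption from the planted CSP conjecture alone. Our hypergraph is not a uniform one with a dense set added, because it also has structure at intermediate scales. We therefore prove a substitute for the assumption of \cite{ABW10} and not its literal statement. Finally, the arity is a very large constant, so the scheme is not practical.

\section{Model and results}
\label{sec:model}

Logarithms are to base $2$ unless written $\ln$. Adversaries are randomized circuits, and the \emph{advantage} of a circuit on two distributions is the absolute difference of its acceptance probabilities. Constants used by algorithms are taken to be rational.

\subsubsection*{Planted CSP's}

We use the model of \cite{FPV15,FPV18}. A \emph{clause} is an ordered $k$-tuple of literals on distinct variables. For an assignment $\sigma\in\{\pm1\}^n$, write $\sigma(C)\in\{\pm1\}^k$ for the values of the literals of $C$, where $+1$ means true. Let $\one$ be the all-true pattern.

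\begin{defn}
Let $Q$ be a distribution on $\{\pm1\}^k$. To sample from $Q_\sigma$, draw $z\sim Q$ and then a uniform clause $C$ with $\sigma(C)=z$. The \emph{distribution complexity} of $Q$ is the least size of a nonempty set on which $Q$ has a nonzero Fourier coefficient.
\end{defn}

\begin{defn}
A planting distribution $Q$, possibly depending on $n$, is \emph{hard with $m(n)$ clauses} if the following holds for every polynomial-size circuit family and all large $n$. There is a $\sigma$ for which the circuit, given $\lfloor m(n)\rfloor$ independent samples from $Q_\sigma$, outputs $\sigma$ or $-\sigma$ with probability less than $0.9$.
\end{defn}

By symmetry it makes no difference whether $\sigma$ is worst-case or uniform. Hardness with $m$ clauses implies hardness with fewer.

Identify $\F_2^k$ with $\{\pm1\}^k$ so that the zero vector is $\one$. For a linear code $\cL\subsetneq\F_2^k$ and $\rho\in(0,1)$, let $Q^{\cL,\rho}$ be uniform on $\cL$ with probability $\rho$ and uniform on $\{\pm1\}^k$ otherwise. Its Fourier coefficients are supported on $\cL^\perp$. Its distribution complexity is therefore the \emph{dual distance} of $\cL$, the least weight of a nonzero word of $\cL^\perp$.

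\begin{hypA}
There are constants $c,\rho\in(0,1)$ such that for every $k$ and every linear code $\cL\subsetneq\F_2^k$ of dual distance $r$, the distribution $Q^{\cL,\rho}$ is hard with $n^{cr}$ clauses.
\end{hypA}

The conjecture of \cite{FPV18} says that for every $Q$ and every constant noise rate, distinguishing planted from uniform clauses takes $\tilde\Omega(n^{r/2})$ clauses. A candidate assignment can be tested on a constant number of fresh clauses. So the conjecture, read for circuits and all large $n$, implies Hypothesis A for every $c<1/2$ and every $\rho$. We need only one pair $(c,\rho)$, however small.

\subsubsection*{Hidden dense sets}

For a set $S$, let $\cE(S)$ be the set of ordered $k$-tuples of distinct elements of $S$. A \emph{hypergraph} on $[N]$ is a list of edges from $\cE([N])$. It is \emph{uniform} if the edges are independent and uniformly distributed. Throughout, $N$ is a power of two.

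\begin{thm}
\label{thm:hide}
Assume Hypothesis A. For every $\gamma\in(0,1)$ and $0<\eps\le c\gamma/20$ there is a $\del>0$ such that the following holds for all sufficiently large $k$. Put
\[ m=\lfloor N^{\eps k}\rfloor, \qquad K=2^{\lfloor\gamma\log N\rfloor}. \]
A polynomial-time algorithm samples a hypergraph $H$ on $[N]$ with $m$ edges, together with a set $S$ of $K$ vertices, such that:
\begin{enumerate}
\item For all large $N$, at least $N^{\del k}$ edges of $H$ lie inside $S$, except with probability $\exp(-N^{\del k})$.
\item Every polynomial-size circuit family has advantage at most $3/K$ on $H$ and a uniform hypergraph with $m$ edges, for all large $N$.
\end{enumerate}
\end{thm}

A uniform hypergraph has no such set, as the following standard estimate shows.

\begin{prop}
\label{prop:exp}
Fix $k$ and $\gamma\in(0,1)$, and let $m\le N^{\gamma k/8}$. With probability $1-o(1)$, for every $1\le s\le N^{1-\gamma}$, any $s$ edges of a uniform hypergraph cover more than $3ks/4$ vertices. In particular their incidence vectors are linearly independent over $\F_2$.
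\end{prop}

\begin{proof}
Expose the $ks$ entries of $s$ given edges one at a time. Each repeats an earlier entry with conditional probability at most $2kN^{-\gamma}$. So the probability that some $s$ edges have at least $ks/4$ repeats is at most
\[ \left(m\,2^k(2kN^{-\gamma})^{k/4}\right)^s=\left(O(N^{-\gamma k/8})\right)^s. \]
The sum over $s$ is $o(1)$. Edges whose incidence vectors sum to zero cover at most $ks/2$ vertices.
\end{proof}

\begin{cor}
\label{cor:cert}
Assume Hypothesis A and let $\gamma\in(0,1)$. There are $k$ and $m\le N^{\gamma k/8}$ for which no polynomial-size circuit family does both of the following for infinitely many $N$: accept a uniform hypergraph with probability at least $1/2$, and reject every hypergraph that has $N$ distinct edges inside a set of at most $N^\gamma$ vertices.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:hide} with $\eps=c\gamma/20$ and $k\ge1/\del$. By Proposition \ref{prop:exp}, a uniform hypergraph has two edges on the same vertex set with probability $o(1)$. This property can be tested efficiently, so the same holds for $H$. A circuit as in the statement would therefore accept $H$ with probability $o(1)$, contradicting part 2.
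\end{proof}

\subsubsection*{Public-key encryption}

\emph{Noisy $k$-XOR} with noise rate $\eta$, also called sparse LPN, is the planted CSP with
\[ Q(z)=2^{-k}\left(1+(1-2\eta)z_1\cdots z_k\right). \]
Record for each clause its variables and the parity of its negations. This turns $m$ planted clauses into a pair $(A,Ax+e)$ over $\F_2$, where $A$ is the incidence matrix of a uniform hypergraph, $x$ encodes $\sigma$, and $e$ has independent Bernoulli$(\eta)$ entries. It turns uniform clauses into $A$ and an independent uniform vector.

\begin{hypB}
There are constants $c',\nu\in(0,1)$ such that, for infinitely many $k$, noisy $k$-XOR with noise rate $n^{-\nu}$ is hard with $n^{c'k}$ clauses.
\end{hypB}

This is a weak form of the sparse LPN assumption used, for instance, in \cite{ABW10,DIJL23}. It becomes weaker as $c'$ and $\nu$ decrease. If $c'\le\gamma/8$, then by Proposition \ref{prop:exp}, for almost all $A$, every nonzero linear function of $Ax+e$ has bias at most $\exp(-2n^{1-\gamma-\nu})$.

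The next hypothesis is an alternative with constant noise, in which the variables take vector values. It is less studied, and we do not derive it from the scalar problem.

\begin{hypC}
There are constants $c',\nu,\theta\in(0,1)$ such that the following holds for infinitely many $k$. Let $A$ be the incidence matrix of a uniform hypergraph on $[n]$ with $\lfloor n^{c'k}\rfloor$ edges. Let $X$ be a uniform $n\times\lfloor n^\nu\rfloor$ matrix over $\F_2$. Let each row of $Z$ independently be zero with probability $\theta$ and uniform otherwise. Then every polynomial-size circuit family has advantage at most $1/4$ on $(A,AX+Z)$ and $(A,U)$ for all large $n$, where $U$ is a uniform matrix.
\end{hypC}

\begin{thm}
\label{thm:pke}
Assume Hypothesis A, and either Hypothesis B or Hypothesis C. Then there is a semantically secure public-key encryption scheme with negligible decryption error.
\end{thm}

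\section{The sampler}
\label{sec:sampler}

The planting distributions come from the Gilbert--Varshamov argument.

\begin{lem}
\label{lem:code}
For $2\le r\le k$ there is a linear code $\cL_r\subsetneq\F_2^k$ with dual distance at least $r$ and dimension at most $r\log(ek/r)+1$.
\end{lem}

\begin{proof}
Let $d=\lceil r\log(ek/r)\rceil$. Choose $k$ columns in $\F_2^d$ one at a time, so that none is a sum of at most $r-2$ earlier ones (the empty sum included). This is possible because fewer than $\sum_{i\le r}\binom ki\le(ek/r)^r\le2^d$ vectors are forbidden at each step. Any $r-1$ columns are independent, so the row space has dual distance at least $r$. If the row space is all of $\F_2^k$, use the even-weight code instead. It has smaller dimension and dual distance $k$.
\end{proof}

Fix these finitely many codes and put $Q^{(r)}=Q^{\cL_r,\rho}$. Every linear code contains the zero vector, so
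\begin{equation}
\label{eq:atom}
\log\frac1{Q^{(r)}(\one)}\le r\log\frac{ek}{r}+1+\log\frac1\rho .
\end{equation}
By Hypothesis A, $Q^{(r)}$ is hard with $n^{cr}$ clauses.

The sampler builds sets $[N]=S_0\supset S_1\supset\dots\supset S_T$, where $T=\log(N/K)$ and $|S_j|=N/2^j$. In round $j$ we list $S_j$ in increasing order and pair consecutive elements. Each pair is regarded as a variable and its negation, so there are $n_j=N/2^{j+1}\ge K$ variables. An edge is a \emph{clause of round $j$} if it lies inside $S_j$ and contains no complementary pair. Let $\alpha_j$ be the fraction of $\cE(S_j)$ made up of clauses. It depends only on $n_j$ and $k$, and for large $N$,
\begin{equation}
\label{eq:alpha}
\alpha_j\ge1-\binom k2\frac1{2n_j-1}\ge\frac12 .
\end{equation}

\begin{center}
\fbox{\parbox{0.95\textwidth}{
\textbf{Algorithm: Nested Planting.}
\begin{enumerate}
\item Let $H_0$ be a uniform hypergraph on $S_0=[N]$ with $m$ edges. Set $\mu_0=m$.
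\item For $j=0,\dots,T-1$:
\begin{enumerate}
\item Set
\[ r_j=\left\lceil\frac{5\log\mu_j}{c\log K}\right\rceil,\qquad \mu_{j+1}=\mu_j\,\alpha_j\,Q^{(r_j)}(\one). \]
\item Choose a uniform assignment $\sigma_j$ to the $n_j$ variables of round $j$.
\item Form $H_{j+1}$ from $H_j$ by replacing each clause of round $j$ with an independent sample from $Q^{(r_j)}_{\sigma_j}$. Leave all other edges unchanged.
\item Let $S_{j+1}$ be the set of literals that are true under $\sigma_j$.
\end{enumerate}
\item Return $H=H_T$ and $S=S_T$.
\end{enumerate}
}}
\end{center}

The numbers $\mu_j$ and $r_j$ are deterministic. The algorithm makes $T\le\log N$ passes over the edges, so it runs in polynomial time. Its analysis, in Section \ref{sec:analysis}, has three steps.

\begin{itemize}
\item \textbf{Step 1.} The edges inside $S_j$ at the start of round $j$ are uniform, and their expected number is $\mu_j$. Each round is thus an exact instance of the planted CSP model.
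\item \textbf{Step 2.} Every $r_j$ is a valid complexity, and $\mu_j\ge N^{\Omega(k)}$ in all rounds.
\item \textbf{Step 3.} Round $j$ plants at most $n_j^{cr_j/4}$ clauses. A circuit that noticed it could be used to recover an assignment from $n_j^{cr_j}$ clauses.
\end{itemize}

\section{From hidden dense sets to public-key encryption}
\label{sec:pke}

In this section we deduce Theorem \ref{thm:pke} from Theorem \ref{thm:hide}. The scheme follows the design of \cite{ABW10}. Decryption is a rank test, as in the decoding of interleaved codes \cite{MK90}, which lets us treat Hypotheses B and C together.

Put $\gamma=\nu/2$ and $\eps=\min\{c\gamma/20,\,c'/4\}$, and take $\del$ from Theorem \ref{thm:hide}. Fix an arity $k$ for which the assumed Hypothesis B or C holds, large enough that Theorem \ref{thm:hide} applies, $\del k\ge1$, and $c'k\ge12$. Under Hypothesis B set $\theta=1/2$. Let $s=\lceil4K/\theta\rceil$, so that $s=O(N^{\nu/2})$.

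The \emph{noise matrix} $Z\in\F_2^{m\times2s}$ is drawn as follows. Under Hypothesis B its entries are independent Bernoulli$(N^{-\nu})$. Under Hypothesis C each row is independently zero with probability $\theta$ and uniform otherwise. In both cases, for large $N$, the rows are independent and each is zero with probability at least $\theta$.

\begin{center}
\fbox{\parbox{0.95\textwidth}{
\textbf{The basic scheme.}
\begin{itemize}
\item \emph{Keys.} Sample $(H,S)$ by Nested Planting. The public key is the $m\times N$ incidence matrix $A$ of $H$. The secret key is a set $R$ of $s$ rows whose edges lie inside $S$. If there are not enough such rows, take $R$ to be arbitrary.
\item \emph{Encryption.} To encrypt $0$, send $Y=AX+Z$ for a uniform $X\in\F_2^{N\times2s}$. To encrypt $1$, send a uniform $Y\in\F_2^{m\times2s}$.
\item \emph{Decryption.} Output $1$ if the rows of $Y$ indexed by $R$ are linearly independent, and $0$ otherwise.
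\end{itemize}
}}
\end{center}

\begin{lem}
\label{lem:correct}
The basic scheme decrypts correctly with probability $1-\exp(-\Omega(K))$.
\end{lem}

\begin{proof}
Since $s\le N\le N^{\del k}$, key generation finds $s$ edges inside $S$ except with probability $e^{-N}$. A uniform $s\times2s$ matrix has dependent rows with probability at most $2^{-s}$, which settles encryptions of $1$.

In an encryption of $0$, every row of $AX$ indexed by $R$ lies in the span of the $K$ rows of $X$ indexed by $S$. The expected number of rows in $R$ on which $Z$ vanishes is at least $\theta s\ge4K$. By the Chernoff bound there are at least $2K$ of them, except with probability $e^{-K/2}$. The corresponding rows of $Y$ lie in a space of dimension at most $K$, so they are dependent.
\end{proof}

\begin{lem}
\label{lem:secure}
Given the public key, every polynomial-size circuit family has advantage at most $1/3$ on encryptions of $0$ and of $1$, for all large $N$.
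\end{lem}

\begin{proof}
Let $A_0$ be the incidence matrix of a uniform hypergraph with $m$ edges. Consider the four distributions
\[ (A,AX+Z),\qquad(A_0,A_0X+Z),\qquad(A_0,U),\qquad(A,U). \]
Encryption is efficient and uses only the public key. By Theorem \ref{thm:hide}, the advantage on the first two distributions is at most $3/K$, and so is the advantage on the last two.

It remains to compare the middle two. Under Hypothesis C the advantage is at most $1/4$, because they are obtained from the distributions in the hypothesis by discarding rows and columns. Under Hypothesis B, replace the $2s$ columns of $A_0X+Z$ by uniform ones, one at a time. The columns are independent given $A_0$, and each can be sampled from $A_0$. So each step is one instance of distinguishing noisy $k$-XOR from uniform, with $m\le N^{c'k/4}$ clauses. By Lemma \ref{lem:s2d} below, each step contributes at most $1/N$, for a total of $2s/N=o(1)$.

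In both cases the sum is at most $1/4+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pke}]
We use Yao's XOR lemma in the following form \cite{GNW11}. Let $(V,b)$ be a random string of length polynomial in $N$ together with a random bit. Suppose that every polynomial-size circuit family predicts $b$ from $V$ with probability at most $2/3$ for all large $N$. Then, for $N$ independent copies $(V_i,b_i)$, every polynomial-size circuit family predicts $b_1\oplus\dots\oplus b_N$ from $(V_1,\dots,V_N)$ with probability at most $1/2+N^{-\omega(1)}$.

The final scheme uses $N$ independent key pairs of the basic scheme. To encrypt a bit, split it into $N$ uniform shares whose XOR is that bit, and encrypt the $i$th share under the $i$th key. By Lemma \ref{lem:correct}, decryption fails with probability at most $N\exp(-\Omega(K))$.

If the message is a uniform bit, the shares $b_i$ are independent and uniform. Let $V_i$ consist of the $i$th public key and ciphertext. Lemma \ref{lem:secure} supplies the assumption of the XOR lemma, so the message can be predicted with only negligible advantage. This is semantic security for one bit. Longer messages are encrypted bit by bit.
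\end{proof}

\section{Comparison with planting at a fixed complexity}
\label{sec:fixed}

The obvious way to iterate Feige's observation is to use the same planting distribution in every round. If its complexity is $r$, the algorithm of \cite{FPV15} exposes the first round once $m$ exceeds $N^{r/2}$ by a logarithmic factor. Below $N^{r/2}$ edges there is a barrier.

\begin{prop}
\label{prop:sqrt}
Run the sampler with any planting distributions of complexity at least $r\ge3$, and with $m\le N^{r/2}$. If the expected number of edges inside $S$ is at least $K$, then $K\ge\sqrt N$.
\end{prop}

\begin{proof}
Any $r-1$ coordinates of such a distribution are uniform, so it gives $\one$ probability at most $2^{-(r-1)}$. The expected number of edges inside $S$ is therefore at most $N^{r/2}(K/N)^{r-1}$. This is at least $K$ only if $K^{r-2}\ge N^{(r-2)/2}$.
\end{proof}

A receiver who performs Gaussian elimination on $K$ variables needs a scalar noise rate of about $1/K$. A fixed complexity would thus lead back to Alekhnovich's noise rate $N^{-1/2}$.

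The following idealized calculation, which is not used in the proofs, shows why a varying complexity does better. Let $x$ be the logarithm of the size of the current set, and $y$ the logarithm of the number of edges in it. Hiding the current round takes complexity $r\approx2y/x$. The round lowers $x$ by $1$ and, at best, lowers $y$ by about $r$. Then $dy/dx=2y/x$, so $y$ is proportional to $x^2$. With $r$ fixed, $y$ follows the tangent to this parabola, which reaches zero at $x=\frac12\log N$. The parabola itself reaches zero only at $x=0$.

Binary codes lose an extra factor $\log(ek/r)$ in each round, and this factor grows as $r$ falls. In terms of $u=r/k$, the decay is then governed by $u'=-O(u\ln(e/u))$. Since $\int_0^1du/(u\ln(e/u))$ diverges, $u$ still cannot reach zero in bounded time. Lemma \ref{lem:growth} is the discrete form of this fact.

\section{Analysis of nested planting}
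\label{sec:analysis}

We first fix the constants. Let
\[ u=\frac{5\eps}{c\gamma}\le\frac14,\qquad v_*=e^{80/(c\gamma)}\ln\frac{2e}{u},\qquad u_*=e^{1-v_*},\qquad \del=\frac{c\gamma u_*}{20}. \]
None of these depends on $k$ or $N$. Let $k$ be any integer with
\begin{equation}
\label{eq:k}
ku_*\ge\max\{12/c,\ 2+\log(1/\rho)\},
\end{equation}
and let $N$ be large in terms of $k$. The first lemma shows that the sampler is well defined and that many edges survive.

\begin{lem}
\label{lem:growth}
We have $12/c\le r_j\le k$ for $0\le j<T$, and $\mu_j\ge N^{2\del k}$ for $0\le j\le T$.
\end{lem}

\begin{proof}
Define
\[ u_j=\frac{5\log\mu_j}{ck\log K},\qquad v_j=\ln\frac e{u_j},\qquad \tau=\frac{20}{c\log K}, \]
so that $r_j=\lceil ku_j\rceil$. As $N\to\infty$ we have $u_0\to u$ and $\tau\to0$. For large $N$, therefore,
\[ \frac u2\le u_0\le\frac12,\qquad \log K\ge\frac\gamma2\log N,\qquad \tau T\le\frac{40}{c\gamma},\qquad \tau v_*\le\frac12 . \]
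We prove by induction on $j\le T$ that $\mu_j$ is defined and
\begin{equation}
\label{eq:ind}
0<u_j\le\frac12,\qquad v_j\le v_0(1+2\tau)^j .
\end{equation}
This holds for $j=0$. Whenever it holds, $v_j\le v_0e^{2\tau T}\le v_*$, and so $u_j\ge u_*$.

Assume \eqref{eq:ind} for some $j<T$. By \eqref{eq:k},
\[ 12/c\le ku_j\le r_j\le2ku_j\le k, \]
so $Q^{(r_j)}$ and $\mu_{j+1}$ are defined. By \eqref{eq:atom} and \eqref{eq:alpha},
\begin{align*}
\log\mu_j-\log\mu_{j+1}&\le r_j\log\frac{ek}{r_j}+2+\log\frac1\rho\\
&\le\frac{2}{\ln2}\,ku_jv_j+ku_j\ \le\ 4ku_jv_j ,
\end{align*}
where we used \eqref{eq:k} and $v_j\ge1$. Multiplying by $5/(ck\log K)$ gives
\[ u_{j+1}\ge u_j(1-\tau v_j)>0 . \]
Also $u_{j+1}\le u_j$, since $\mu_{j+1}\le\mu_j$. Finally, $-\ln(1-t)\le2t$ for $0\le t\le1/2$, so
\[ v_{j+1}\le v_j-\ln(1-\tau v_j)\le(1+2\tau)v_j . \]
This completes the induction. For every $j\le T$ we now have
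\[ \log\mu_j=\frac{cku_j}{5}\log K\ge\frac{c\gamma u_*}{10}\,k\log N=2\del k\log N. \qedhere \]
\end{proof}

Next we identify the distribution of the edges at the start of each round.

\begin{lem}
\label{lem:uniform}
Let $0\le j\le T$ and condition on $\sigma_0,\dots,\sigma_{j-1}$. The edges of $H_j$ are independent and identically distributed. Each lies inside $S_j$ with probability $\mu_j/m$, and given that it does, it is uniform on $\cE(S_j)$.
\end{lem}

\begin{proof}
The claim is clear for $j=0$. Suppose it holds for $j$, and condition also on $\sigma_j$, which is independent of $H_j$. Round $j$ treats the edges independently and in the same way, so they remain independent and identically distributed.

An edge that is not replaced has a vertex outside $S_j$ or contains a complementary pair. In neither case does it lie inside $S_{j+1}$. An edge is replaced with probability $\alpha_j\mu_j/m$. Its replacement lies inside $S_{j+1}$ exactly when its pattern is $\one$, which has probability $Q^{(r_j)}(\one)$. The product of these two probabilities is $\mu_{j+1}/m$.

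Given the pattern $\one$, the replacement is uniform among clauses of true literals. The set $S_{j+1}$ contains exactly one literal of each variable, so these clauses are precisely the elements of $\cE(S_{j+1})$.
\end{proof}

The last ingredient turns a distinguisher into a recovery algorithm. The reduction does not use a description of $Q$, so $Q$ may depend on $n$.

\begin{lem}
\label{lem:s2d}
Fix $k$ and $a\ge12$, and suppose that $Q$ is hard with $n^a$ clauses. Let $M=\lfloor n^{a/4}\rfloor$. For all large $n$, every polynomial-size circuit family has advantage at most $1/n$ on the following two distributions: $M$ independent samples from $Q_\sigma$ for a uniform $\sigma$, and $M$ independent uniform clauses. The same holds with fewer clauses.
\end{lem}

\begin{proof}
The last sentence follows from the rest, since a circuit may ignore clauses. Suppose that $D$ has advantage greater than $1/n$. Let $\Gamma$ be the group of maps that permute the variables and negate some of them. Let $D'$ apply one uniform element of $\Gamma$ to all of its input clauses and then run $D$. For every fixed $\sigma$, the advantage of $D'$ on $Q_\sigma^M$ and uniform clauses equals that of $D$. Fix $\sigma$; we show how to recover $\pm\sigma$.

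\emph{A score for each clause.} Given a clause $C$, choose $i\in[M]$ uniformly. Run $D'$ on $i-1$ samples from $Q_\sigma$, followed by $C$, followed by $M-i$ uniform clauses. Let $F(C)$ be the probability that $D'$ accepts. By telescoping,
\[ \left|\E_{C\sim Q_\sigma}F(C)-\E_{C\text{ uniform}}F(C)\right|>\frac1{nM}. \]
If $\sigma(C)=\sigma(C')$, some element of $\Gamma$ permutes the true literals among themselves and maps $C$ to $C'$. It preserves $Q_\sigma$, the uniform distribution, and the acceptance probability of $D'$. Hence $F(C)=f(\sigma(C))$ for a function $f$ on $\{\pm1\}^k$. The largest and smallest values of $f$ differ by more than $1/(nM)$. So there are patterns $z,z'$ that differ in one coordinate and satisfy
\[ |f(z)-f(z')|\ge\xi:=\frac1{knM}. \]

\emph{Estimating the scores.} Repeat the experiment $O(\xi^{-2}k\log n)$ times with fresh samples. In each repetition, evaluate all of the at most $(2n)^k$ clauses $C$ using the same planted samples. By Hoeffding's inequality and a union bound, with probability at least $0.9$ we learn every $F(C)$ to within $\xi/10$. The number of planted samples used is $O(M^3n^2\log n)$. This is at most $n^a$ for large $n$, because $a/4\ge3$.

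\emph{Reading off the assignment.} Let $B$ be a set of $k-1$ variables. A \emph{frame} on $B$ is a clause with one position blank and the other positions filled by literals on the variables of $B$. Fill the blank with a literal on a variable outside $B$. The resulting score depends only on the truth value of that literal, and both truth values occur.

The signs of the literals in a frame are free, so some frame on $B$ agrees with $z$ and $z'$ on their common coordinates. The estimated scores of that frame have range at least $0.8\xi$. Choose any frame whose estimated scores have range at least $0.8\xi$. Its two true scores differ by at least $0.6\xi$, so each estimate is at distance at least $0.2\xi$ from their average, on the correct side. The midpoint of the largest and smallest estimates is within $0.1\xi$ of that average. Thresholding at this midpoint separates the true literals from the false ones, and gives $\sigma$ outside $B$ up to a global sign.

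Do this for two disjoint sets $B$, and align the signs using a variable outside both. The result is $\pm\sigma$. The whole procedure has polynomial size, so by the hardness of $Q$ such a $D$ exists for only finitely many $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hide}]
By Lemma \ref{lem:uniform}, the number of edges of $H$ inside $S$ is binomial with mean $\mu_T$. By Lemma \ref{lem:growth}, $\mu_T\ge N^{2\del k}$. The number is below $\mu_T/2$ with probability at most $e^{-\mu_T/8}$. This proves part 1.

For part 2, suppose that a polynomial-size family $D$ has advantage greater than $3/K$ on $H_0$ and $H_T$ for infinitely many $N$. We have $\sum_{j<T}1/n_j\le2/K$, and for large $N$ Lemma \ref{lem:growth} gives $\sum_{j<T}e^{-\mu_j/3}\le1/K$. So for each such large $N$ there is a $j$ for which the advantage of $D$ on $H_j$ and $H_{j+1}$ exceeds
\[ \frac1{n_j}+e^{-\mu_j/3}. \]
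Put $n=n_j$, $r=r_j$ and $M=\lfloor n^{cr/4}\rfloor$. Since $n\ge K$, the definition of $r_j$ gives
\[ n^{cr/4}\ge K^{cr/4}\ge\mu_j^{5/4}, \]
and so $M\ge2\mu_j$ for large $N$.

Consider the following circuit, whose input is a list of $M$ clauses on $n$ variables. It runs the first $j$ rounds of the sampler itself, obtaining $S_j$ and $H_j$. If $H_j$ has more than $M$ clauses of round $j$, it rejects. Otherwise it identifies the $2n$ input literals with $S_j$, overwrites the clauses of round $j$ in order by input clauses, and runs $D$ on the result.

Early rejection is independent of the input. By Lemma \ref{lem:uniform} and the Chernoff bound it has probability at most $e^{-\mu_j/3}$. Apart from this event, the circuit behaves as follows.
\begin{itemize}
\item If the input is drawn from $Q^{(r)}_\sigma$ for a uniform $\sigma$, the circuit performs round $j$ with $\sigma_j=\sigma$. It runs $D$ on $H_{j+1}$.
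\item If the input is uniform, the circuit runs $D$ on a hypergraph distributed as $H_j$. Indeed, condition on $\sigma_0,\dots,\sigma_{j-1}$, on the positions of the clauses of round $j$, and on all other edges. By Lemma \ref{lem:uniform} these clauses are independent and uniform, so overwriting them does not change the distribution.
\end{itemize}
The circuit therefore has advantage greater than $1/n$. Its size is polynomial in $N$, and hence in $n$, since $N\le(2n)^{1/\gamma}$.

As $N$ grows, $n\ge K$ tends to infinity, while $r$ takes at most $k$ values. Some value $r$ thus occurs for infinitely many $n$. The distribution $Q^{(r)}$ is hard with $n^{cr}$ clauses by Hypothesis A, and $cr\ge12$ by Lemma \ref{lem:growth}. This contradicts Lemma \ref{lem:s2d} with $a=cr$.
\end{proof}

\end{document}
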